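\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Simply Connected Calabi--Yau Threefolds\\ with Hodge Numbers $(0,0)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A K\"ahler Calabi--Yau threefold has $h^{1,1}\ge 1$, and a Clemens manifold has $h^{1,1}=0$ but $h^{2,1}\ge 1$. We prove that both numbers can vanish. There are infinitely many topological types of simply connected compact complex threefolds with trivial canonical bundle that satisfy the $\partial\db$-lemma and have $h^{1,1}=h^{2,1}=0$. They have no deformations, no nontrivial line bundles and no divisors. The construction combines hyperbolic Dehn filling with a transition through a $D_4$ singularity.
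\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $Y$ be a simply connected compact complex threefold with trivial canonical bundle. If $Y$ is K\"ahler, then $h^{1,1}(Y)\ge1$. Clemens and Friedman \cite{Fri86,Fri91} found examples with $b_2=0$ by contracting rational curves in a projective Calabi--Yau threefold and smoothing the resulting nodes. These Clemens manifolds are the basis of Reid's proposal for connecting Calabi--Yau moduli spaces \cite{Rei87}, and they occur on the connected sum of $k$ copies of $S^3\times S^3$ for each $k\ge2$ \cite{LT}. Friedman \cite{Fri19} proved the $\partial\db$-lemma for general Clemens manifolds. C.~Li \cite{Li} proved it for all small smoothings and showed that $H^3$ is polarized. Chen \cite{Che} and Sano \cite{San} have since treated smoothings of normal crossing varieties.

Thus a Calabi--Yau threefold can keep its Hodge theory after losing all of its $(1,1)$-classes. However, the smoothing parameter is a new modulus, so that a Clemens manifold has $h^{2,1}\ge1$. It is natural to ask whether $h^{1,1}$ and $h^{2,1}$ can vanish together. This is the case $k=1$ at the level of Hodge numbers, and to our knowledge no simply connected example was known. The usual constructions do not reach it: smoothing produces moduli, while fibrations over projective varieties and crepant resolutions of quotient singularities produce divisors. We answer the question affirmatively.

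\begin{thm}\label{thm-main}
There are infinitely many pairwise non-homeomorphic simply connected compact complex threefolds $Y$ with trivial canonical bundle that satisfy the $\partial\db$-lemma and have
\[
h^{1,1}(Y)=h^{2,1}(Y)=0 .
\]
The only nonzero Hodge numbers of $Y$ are $h^{0,0}=h^{3,0}=h^{0,3}=h^{3,3}=1$, and the cup product polarizes $H^3(Y)$.
\end{thm}

Such a $Y$ has the rational cohomology of $S^3\times S^3$, and it is infinitesimally rigid. What we actually prove is the following.

\begin{thm}\label{thm-precise}
For every positive multiple $m$ of $4$ there is a simply connected compact complex threefold $Y$ with $c_1(Y)=0$ in $H^2(Y;\bZ)$ such that
\begin{equation}\label{eq-van}
H^q(Y,\Omega^1_Y)=0\quad\text{for all }q,
\end{equation}
and $\dim H^2(Y;\bZ/2)\ge 2m^2-1$.
\end{thm}

Let us deduce Theorem \ref{thm-main}. By Serre duality $H^q(Y,\Omega_Y^2)=0$ for all $q$. Hence $H^1(Y,\cO_Y)$ survives in the Hodge--de Rham spectral sequence, and it vanishes because $b_1=0$. So $K_Y$ is trivial, and duality gives the stated Hodge numbers. The spectral sequence degenerates for degree reasons. If $\Omega$ is a holomorphic volume form, then $\sqrt{-1}\int\Omega\wedge\bar\Omega>0$, so $H^3=\bC\Omega\oplus\bC\bar\Omega$ is a polarized Hodge structure. The $\partial\db$-lemma follows from \cite[5.21]{DGMS}. Since $H^2(Y;\bZ)=0$, we also get $\mathrm{Pic}(Y)=0$, and so $Y$ has no divisors.

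The idea of the construction is visible in the family
\begin{equation}\label{eq-family}
xy=zw(z+w-\ep)+t,\qquad \ep\neq0 .
\end{equation}
At $t=0$ there are three nodes, whose exceptional curves satisfy one linear relation. Smoothing them lowers $h^{1,1}$ by two and creates the modulus $t$. At $t=\ep^3/27$ a single new node appears, with a homologically nontrivial vanishing cycle. Its small resolution removes the modulus and does not change $h^{1,1}$.

To perform both steps inside a compact manifold we need $\ep$ to be very small. So we need rigid threefolds whose second homology is spanned by pairs of rational curves that almost meet. We obtain them from hyperbolic $3$-orbifolds by a variant of the construction of Fine and Panov \cite{FP}. The curves come from geodesic arcs, and they meet when the arcs cross at a right angle. We find a cusped orbifold with exactly the required crossings. Long Dehn fillings then separate the curves slightly.

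\begin{rem}
Theorem \ref{thm-main} does not give such a complex structure on $S^3\times S^3$ itself, since in all of our examples the finite group $H_2(Y;\bZ)$ is nonzero. Simple connectivity is the main difficulty. Without it, Lemma \ref{lem-gap} below gives examples directly from hyperbolic rational homology spheres.
\end{rem}

\section{Data of the limiting threefold}

\subsection{Orbifolds and rational curves}

Let $G=\mathrm{PSL}_2(\bC)$ act on $\bH^3$, and let $K=\mathrm{SO}(3)$ be the stabilizer of a point. Fix three orthogonal geodesics $\ell_1,\ell_2,\ell_3$ through this point. Let $F=\{1,f_1,f_2,f_3\}\subset K$ consist of the identity and the half-turns about them. The infinitesimal rotations about the $\ell_a$ define left-invariant holomorphic vector fields $e_1,e_2,e_3$ on $G$, with $[e_1,e_2]=e_3$ and cyclically.

Let $O=\Gamma\backslash\bH^3$ be an orientable orbifold of finite volume. We always assume that its singular set is a compact trivalent graph without circle components, with all edges of order two. Put
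\[
\bar X=\Gamma\backslash G/F .
\]
The stabilizer of $g\in G$ in $\Gamma\times F$ is $F\cap g^{-1}\Gamma g$, acting through the adjoint representation. So $\bar X$ is locally isomorphic to $\bC^3/F$. The blow-up $\pi:X\to\bar X$ of the reduced singular locus is locally the symmetric toric crepant resolution of $\bC^3/F$. The invariant volume form of $G$ trivializes $K_X$.

For a geodesic $\ell$ and $a\in\{1,2,3\}$ set
\[
T(\ell,a)=\{g\in G:\ g\ell_a=\ell\}.
\]
This is a union of two copies of $\bC^*$, which are tangent to $e_a$ and exchanged by $F$. The quotient $\mathrm{Stab}_\Gamma(\ell)\backslash T(\ell,a)/F$ injects into $\bar X$. Suppose that $\mathrm{Stab}_\Gamma(\ell)$ acts on $\ell$ through an infinite dihedral group. Then this quotient is an elliptic curve divided by an involution with four fixed points, so it is $\bP^1$.

The singular locus of $\bar X$ consists of the curves of this form for which $\ell$ is the axis of a half-turn in $\Gamma$. Therefore the exceptional divisor $E$ of $\pi$ has one component $E_{a,e}$ for each $a$ and each edge $e$ of the graph. Each $E_{a,e}$ is a smooth rational surface.

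\begin{lem}\label{lem-X}
\begin{enumerate}[(i)]
\item $R\pi_*\Omega^1_X(\log E)$ is the sheaf $\Omega^{[1]}_{\bar X}$ of orbifold $1$-forms.
\item If the underlying space of $O$ is simply connected, then so is $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) In the toric model, let $D_1,D_2,D_3$ be the strict transforms of the coordinate divisors $\bar D_j$. Taking residues gives
\[
0\to\Omega^1(\log E)\to\cO^{3}\to\textstyle\bigoplus_j\cO_{D_j}\to0 .
\]
The last two sheaves have no higher direct images. The map $\cO^3\to\bigoplus\cO_{\bar D_j}$ is onto, and its kernel is $\Omega^{[1]}$.

(ii) Write $\bar X$ as a quotient of $\mathrm{SL}_2(\bC)$. By \cite{Arm}, $\pi_1(\bar X)$ is the acting group modulo the subgroup generated by the elements with fixed points. Any two traceless elements of $\mathrm{SL}_2(\bC)$ are conjugate. So this subgroup contains every lift of $(\gamma,f_a)$ with $\gamma\in\Gamma$ a half-turn. It therefore contains the centre, the lifts of $F$, and the lifts of all half-turns in $\Gamma$. The half-turns generate $\Gamma$, again by \cite{Arm}. Finally, resolving quotient singularities does not change $\pi_1$ \cite[7.8]{Kol}.
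\end{proof}

By an \emph{arc} we mean a geodesic segment $\alpha$ in $O$, possibly with self-crossings, that meets the singular graph exactly at its two ends, perpendicularly and away from the vertices. A lift of $\alpha$ extends to a geodesic $\ell$ with infinite dihedral stabilizer. Let $R(\alpha,a)\subset X$ be the strict transform of the image of $T(\ell,a)$. We call $a$ its \emph{type}. Let $n_e(\alpha)$ be the number of ends of $\alpha$ on the edge $e$.

\begin{lem}\label{lem-curves}
\begin{enumerate}[(i)]
\item $R(\alpha,a)$ is a smooth rational curve with normal bundle $\cO(-1)^{\oplus2}$, and
\[
R(\alpha,a)\cdot E_{b,e}=(1-\delta_{ab})\,n_e(\alpha).
\]
\item Distinct curves of the same type are disjoint. If $a\ne b$, the points of $R(\alpha,a)\cap R(\beta,b)$ correspond bijectively to the perpendicular crossings of $\alpha$ and $\beta$ at interior points. The two tangent directions there are distinct.
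\item If two such curves meet in exactly one point, their union $C$ satisfies $H^0(C,N_C)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) A point $g\in T(\ell,a)$ has nontrivial stabilizer exactly when $g\ell_b$ is a singular axis for some $b\neq a$. This gives one point of $\bar X$ for each end of $\alpha$ and each $b\ne a$. Near it the stabilizer acts by $(x,y,z)\mapsto(-x,-y,z)$, and the curve is the $x$-axis. In the chart $(x^2,y/x,z)$ of $X$, the strict transform is smooth and transverse to $E$. The chart also shows that its normal sheaf is the invariant direct image of the normal bundle of the elliptic double cover.

The latter bundle is $Le_b\oplus Le_c$, where $\{a,b,c\}=\{1,2,3\}$ and $L$ is flat. The translation coming from $\Gamma$ acts on $L$ by $1$, and $f_a$ acts by $-1$. So $L$ has order two and has no cohomology. The normal bundle of $R(\alpha,a)$ then has no cohomology either, so it is $\cO(-1)^{\oplus2}$.

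(ii) The sets $T(\ell,a)$ and $T(\ell',a)$ meet only if $\ell=\ell'$. For $a\ne b$, the sets $T(\ell,a)$ and $T(\ell',b)$ meet exactly when $\ell$ and $\ell'$ cross perpendicularly. They then meet in one $F$-orbit, with tangents $e_a$ and $e_b$. Suppose the crossing is at an end of the arcs. Then $g\ell_c$ is the singular axis, so the point is singular in $\bar X$, and the blow-up separates the two directions.

(iii) We may take the types to be $1$ and $2$. Near the intersection point $g_0$ use the coordinates $g_0\exp(xe_1)\exp(ye_2)\exp(ze_3)$. Then $C=\{xy=z=0\}$. A section of $N_C$ sends $xy\mapsto s_1$ and $z\mapsto s_2$, with $s_i\in\cO_C$. On the two components it induces the meromorphic normal fields
\[
\frac{s_1}{x}\,e_2+s_2e_3,\qquad \frac{s_1}{y}\,(\cos y\;e_1+\sin y\;e_3)+s_2e_3 .
\]
Their $e_3$-components have no poles. They are therefore holomorphic sections of the bundles $L$, and they vanish. This gives $s_2(0)=0$ and $s_1(0)+s_2(0)=0$. So both normal fields are holomorphic, and they vanish by (i).
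\end{proof}

\begin{lem}\label{lem-D4}
Let $C=C_1\cup C_2$ be a nodal union of two $(-1,-1)$-curves in a complex threefold, meeting in one point. Assume $H^0(N_C)=0$.
\begin{enumerate}[(i)]
\item A neighbourhood $U$ of $C$ is a small resolution of $V=\{xy=zw(z+w)\}$.
\item Any holomorphic deformation $U_u$ of $U$ is, near $C$, a simultaneous small resolution of
\[
xy=zw(z+w-\ep(u)),
\]
where $\ep$ is holomorphic and $\ep(0)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $N_C|_{C_i}=\cO\oplus\cO(-1)$. The hypothesis says that the two subbundles $\cO$ differ at the node.

We first show that $C$ is contractible. Blow up $C$, with exceptional divisor $P=P_1+P_2$. The subbundles $\cO$ give disjoint $(-1)$-sections $\sigma_i\subset P_i\cong\mathbb F_1$, and $-P$ maps $P_i$ to $\bP^2$ by contracting $\sigma_i$. Since $H^0(N_{C_i})=0$, the section of $\cO\subset N_C|_{C_i}$ smooths the node to first order. So $\sigma_i$ avoids the unique singular point of the blow-up. From $P\cdot\sigma_1=0$ and $P_2\cdot\sigma_1=1$ we see that $\sigma_1$ is a $(-1,-1)$-curve, and likewise $\sigma_2$.

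Blow up both $\sigma_i$, with exceptional divisor $Q$, and keep the letter $P$ for the total transform. On the preimage of $C$, the divisor $-Q$ is ample on the fibres of the maps defined by $-P$. So $-(kP+Q)$ is ample there for $k\gg0$. By Grauert's criterion \cite{Gra}, $C$ contracts to a normal point $(V,0)$.

The bundle $N_C^*$ is globally generated, so $H^1(\mathrm{Sym}^nN^*_C)=0$ for all $n\ge0$. Hence $V$ is rational and Gorenstein, and $\mathfrak m/\mathfrak m^2\to H^0(N_C^*)\cong\bC^4$ is onto. Since $V$ has a small resolution, it is a hypersurface double point \cite{Rei83}. The quadratic part of its equation vanishes on the image of the total space of $N_C$ in $\bC^4$, and this image is a union of two distinct hyperplanes. So $V=\{xy=h(z,w)\}$.

By \cite{Kat}, $h=h_1h_2h_3$ with smooth factors, and $U\subset V\times\bP^1\times\bP^1$ is given in affine coordinates $\xi,\eta$ by
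\[
x=\xi h_1,\qquad \xi=\eta h_2,\qquad y\eta=h_3 .
\]
These equations show that $C_1$, $C_2$ and $C$ deform nontrivially over the schemes $\{h_1=h_2=0\}$, $\{h_2=h_3=0\}$ and $\{h_1=h_3=0\}$ respectively. All three curves are infinitesimally rigid. So the $h_i$ are pairwise transverse, and $h$ has type $D_4$.

(ii) A general linear form $v$ in $z,w$ cuts out on $U$ the minimal resolution of an $A_2$ surface singularity. Since $H^1(U,\cO)=0$, the function $v$ extends to the family \cite{Rie}. So the family is a deformation of this resolution with parameters $(v,u)$. It is induced from Brieskorn's versal family \cite{Bri}, so it resolves $xy=\prod_{i=1}^3(z'-a_i(v,u))$.

Take two of the factors as coordinates $z,w$. Up to a unit the third is $z+cw-\ep(u)$, with $c=c(w,u)$ a unit. Now replace $w$ by $cw$ and absorb the units into $x$.
\end{proof}

\subsection{The honeycomb orbifold}

Take a regular right-angled hexagon in $\bH^2\subset\bH^3$. Form the bipyramid whose apexes are the two ideal endpoints of the perpendicular through its centre. The apothem $d$ of the hexagon satisfies $\cosh d=\sqrt2$. So the dihedral angles are $\pi/2$ along the equator and $2\pi/3$ along the other edges.

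Glue opposite upper faces by parabolic translations, and do the same for the lower faces. By Poincar\'e's polyhedron theorem we get a complete orbifold $O_1$ with two torus cusps. Its underlying space is $(\bC/\Lambda)\times\mathbb R$, where $\Lambda=\bZ[\omega]$ and $\omega=e^{2\pi\sqrt{-1}/3}$. Its singular set is the honeycomb graph in the middle level, with cone angle $\pi$.

Fix a positive multiple $m$ of $4$. Let $O_\infty$ be the cover of $O_1$ corresponding to $m\Lambda$, and let $X_\infty$ be the associated threefold. The graph of $O_\infty$ has $2m^2$ vertices and $3m^2$ edges.

\begin{prop}\label{prop-pairs}
$X_\infty$ contains pairwise disjoint curves $C^\nu=C^\nu_1\cup C^\nu_2$ as in Lemma \ref{lem-curves}(iii), such that the intersection matrix $(C^\nu_i\cdot E_{a,e})$ is square and invertible over $\mathbb Q$.
\end{prop}
\begin{proof}
Consider the $3m$ closed lines in $\bC/m\Lambda$ that pass through the centres of the hexagons in the directions $1,\omega,\omega^2$. Over each of them lies a totally geodesic annulus with two cusps, which meets $m$ edges perpendicularly. Every edge meets exactly one annulus, and it does so once. Two annuli can meet only along the axes of the bipyramids, where they make an angle $\pi/3$.

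The upper half of an annulus is the convex region of the upper half-plane above the circles $|\zeta-(2j+1)|=\sqrt2$, modulo $\zeta\mapsto\zeta+2m$. Its corners $p_j=2j+\sqrt{-1}$ are the points where it meets the edges. We denote these edges by $[j]$, with $j\in\bZ/m$.

Let $\alpha_j$ be the side from $p_j$ to $p_{j+1}$. Let $\beta_j$ be the perpendicular from $p_{j+3}$ to $\alpha_j$, followed by its mirror image in the lower half. The upper half of $\beta_0$ lies on the circle with centre $19/5$ and squared radius $146/25$, and it covers the range $12/7\le\mathrm{Re}\,\zeta\le6$. In particular it meets $\alpha_0$ at an interior point, and it meets the boundary of the region only at its ends.

We claim that the only interior perpendicular crossings among all these arcs are those of $\alpha_j$ with $\beta_j$. Within one annulus, it remains to compare two translates of $\beta_0$. Their centres differ by an even integer $2k$, and orthogonality would require $4k^2=292/25$, which is impossible. Arcs in different annuli can meet only on an axis, where $\mathrm{Re}\,\zeta$ is odd. If their slopes there are $s$ and $s'$, orthogonality requires $|ss'|=\cos(\pi/3)=1/2$. But $s^2$ and $s'^2$ belong to $\{0,8/65,18/55\}$. This proves the claim.

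In every annulus, assign the set $\{a,b\}=\{1,2\}$, $\{2,3\}$ or $\{3,1\}$ to $j$ according as $j\equiv0,1$ or $2\pmod 4$. For each such $j$ take the two curves
\[
R(\alpha_j,a)\cup R(\beta_j,b),\qquad R(\alpha_j,b)\cup R(\beta_j,a).
\]
By the claim and Lemma \ref{lem-curves}(ii), each has exactly one node, and they are pairwise disjoint.

The matrix $(1-\delta_{ab})$ is invertible. So it suffices to show, for each type and each annulus, that the vectors $n(\cdot)$ of the arcs used form a basis of $\bigoplus_j\mathbb Q[j]$. We have
\[
n(\alpha_j)=[j]+[j+1],\qquad n(\beta_j)=2[j+3].
\]
Each type uses $m$ arcs, with $j$ in the residue classes $\{0,2\}$, $\{0,1\}$ or $\{1,2\}$. The $\beta_j$ then give the edges in the classes $\{3,1\}$, $\{3,0\}$ or $\{0,1\}$ respectively. In each case the $\alpha_j$ give the other two classes.
\end{proof}

\subsection{Dehn filling}

We use Thurston's Dehn surgery theorem for orbifolds \cite{DM}, with the asymptotics of \cite{NZ}. The holonomy of $O_1$ lies in a holomorphic family of representations with parameter $u=(u_+,u_-)\in(\bC^2,0)$. The complex lengths of any two nontrivial peripheral elements, one from each cusp, are coordinates on this family. We let $u_\pm$ be the lengths of $1\in\Lambda$. For fixed $k\ge1$ put
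\[
\lambda=n+\omega,\qquad \mu=k\lambda+1 .
\]
Fill the two cusps of $O_\infty$ along $m\lambda$ and $m\mu$. For large $n$ the result is a closed hyperbolic orbifold $O^{(n)}$. Its holonomy is obtained by restricting the representation with parameter
\begin{equation}\label{eq-un}
u_n=\frac{2\pi\sqrt{-1}}{mn}\,\bigl((1,1/k)+o(1)\bigr).
\end{equation}
The $O^{(n)}$ converge smoothly to $O_\infty$ on compact sets. The rest of $O^{(n)}$ consists of two tubes about closed geodesics of length comparable to $n^{-2}$.

Since $\lambda,\mu$ is a basis of $\Lambda$, the underlying space of $O^{(n)}$ is $S^3$. So the associated compact threefold $X_n$ is simply connected.

Deforming the holonomy deforms any relatively compact part of $X_\infty$ holomorphically in $u$. At $u=u_n$ this gives an open subset of $X_n$. Lemma \ref{lem-D4} then attaches a holomorphic function $\ep_\nu(u)$ to each $C^\nu$.

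\begin{prop}\label{prop-eps}
For a suitable $k$ there is an integer $d\ge1$ such that $|\ep_\nu(u_n)|$ is comparable to $n^{-d}$ for every $\nu$.
\end{prop}
\begin{proof}
We first show that $\ep_\nu\not\equiv0$, say for a pair coming from $\alpha_0$ and $\beta_0$. In the group of $O_1$, let $S$ be the half-turn at $p_1$, and let $A$ be the upper translation $p_j\mapsto p_{j+1}$. The lower translation is $B=SA$. The geodesic of $\alpha_0$ is the common perpendicular of the axes of $A^{-1}SA$ and $S$. That of $\beta_0$ is the common perpendicular of the axes of $A^2SA^{-2}$ and $B^2SB^{-2}$.

If $\ep_\nu(u)=0$, the two deformed curves meet, so the two deformed geodesics cross perpendicularly. With half-turns written as traceless matrices, this implies
\begin{equation}\label{eq-trace}
\mathrm{tr}\bigl([A^{-1}SA,\,S]\,[A^2SA^{-2},\,B^2SB^{-2}]\bigr)=0,
\end{equation}
where the brackets are Lie brackets. An irreducible pair $(A,S)$ with $\mathrm{tr}\,S=0$ is determined up to conjugacy by $(\mathrm{tr}\,A,\mathrm{tr}\,B)$, and these traces fill an open set as $u$ varies. So if $\ep_\nu\equiv0$, then \eqref{eq-trace} holds on the whole irreducible variety of pairs $(A,S)$.

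Here is a pair for which it fails. In $\bH^2$, start from a segment $p_0p_1$ of small length $\delta$. Continue it on one side as an equilateral chain with angle $\theta$, and on the other side as an equilateral chain with angle $\pi-\theta$. Let $A$ and $B$ be the shifts of the two chains. Then $B=SA$. The two vertices $p_3$ project to the line $p_0p_1$ at the positions
\[
\delta(1\mp\cos\theta+\cos2\theta)+o(\delta).
\]
These differ when $\theta\neq\pi/2$. So the line through the two vertices is not perpendicular to $p_0p_1$.

The pairs $C^\nu$ are permuted transitively by the translations of $O_\infty$, its rotation of order three, and the normalizer of $F$ in $K$. These symmetries act on our family. So we may take all $\ep_\nu$ to have the same order of vanishing $d\ge1$ at $u=0$. Choose $k$ so that none of their leading homogeneous parts vanishes at $(1,1/k)$, and apply \eqref{eq-un}.
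\end{proof}

\section{Cohomology of the limiting pieces}

The manifold $Y$ will be assembled from three kinds of pieces: the parts of $X_n$ over the Dehn filling tubes, the complement of the $C^\nu$ in $X_\infty$, and a resolved fibre of \eqref{eq-family}. In this section we show that on each piece
\[
\mathsf D=\db+\db^*
\]
is bounded below in $L^2$, on $(0,\bullet)$-forms with values in $\Omega^1$ or in the holomorphic tangent bundle $T$.

Give $G$ the left-invariant Hermitian metric in which the $e_a$ are orthonormal. It is right $K$-invariant. The next lemma is a uniform version of a vanishing theorem of Akhiezer \cite{Akh}.

\begin{lem}\label{lem-gap}
There is $c>0$ with the following property. For every discrete $\Gamma\subset G$, we have $\|\mathsf D\phi\|\ge c\|\phi\|$ for all compactly supported $F$-invariant $(0,\bullet)$-forms $\phi$ on $\Gamma\backslash G$ with values in $\Omega^1$ or $T$.
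\end{lem}
\begin{proof}
In the frame $e_a$ or its dual, $\mathsf D$ acts componentwise, and each component of $\phi$ transforms by a nontrivial character of $F$. Let $P$ be the spectral projection of $\mathsf D$ on scalar forms for the interval $[-c,c]$, with $c\le1$. It suffices to show that, for small $c$, the range of $P$ consists of $K$-invariant forms.

By elliptic estimates, each left-invariant differential operator $h$ is bounded on the range of $P$, uniformly in $\Gamma$ and $c$. Since $P$ commutes with $\db$, we get
\begin{equation}\label{eq-homotopy}
\|P(\db h+h\db)P\|=O(c).
\end{equation}
Let $\mathcal C=\sum e_a^2$ and $\bar{\mathcal C}=\sum\bar e_a^2$ act on the coefficients of forms in the invariant coframe. The Dolbeault complex is the Chevalley--Eilenberg complex of the Lie algebra spanned by the $\bar e_a$. So the Casimir operator $\bar{\mathcal C}$ has the form $\db h+h\db$, as in the proof of Whitehead's lemma. Thus $\|P\bar{\mathcal C}P\|=O(c)$, and taking adjoints gives $\|P\mathcal CP\|=O(c)$.

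The Casimir operator of the right action of $K$ is
\[
\mathcal C_K=\sum_a\bigl(e_a+\db\iota_{\bar e_a}+\iota_{\bar e_a}\db\bigr)^2 .
\]
Since $e_a$ commutes with $\db$, the difference $\mathcal C_K-\mathcal C$ also has the form $\db h+h\db$. By \eqref{eq-homotopy}, $\|P\mathcal C_KP\|=O(c)$. But $K$ commutes with $P$, and the nonzero eigenvalues of $\mathcal C_K$ are bounded away from zero. So $\mathcal C_KP=0$ for small $c$.
\end{proof}

Let $s\in\bC^*$ act on $\bC^4$ by $(s^3x,s^3y,s^2z,s^2w)$. Fix an invariant Hermitian metric $g_{\rm cyl}$ on $\bC^4\setminus0$, and put
\[
r=(|x|^4+|y|^4+|z|^6+|w|^6)^{1/6}.
\]
The other two pieces are
\[
M=X_\infty\setminus\bigcup_\nu C^\nu
\]
and a small resolution $Z$ of
\[
Z_0=\{xy=zw(z+w-1)+1/27\}.
\]
The only singular point of $Z_0$ is the node $(0,0,1/3,1/3)$.

Choose complete Hermitian metrics on $M$ and $Z$ as follows. Over the cusps the metric is the homogeneous one. Near each $C^\nu$, and near infinity in $Z$, it is the restriction of $g_{\rm cyl}$. Let $\rho$ be a smooth positive function equal to $1$ over the cusps and to $r$ on the other ends. We use the norms
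\begin{equation}\label{eq-weights}
\|\rho^{-1/4}\phi\|_{L^2}\ \text{ for values in }\Omega^1,\qquad
\|\rho^{9/4}\phi\|_{L^2}\ \text{ for values in }T,
\end{equation}
and we take adjoints with respect to them.

\begin{prop}\label{prop-gap}
On $M$ and on $Z$, the operator $\mathsf D$ is bounded below, for values in $\Omega^1$ and in $T$.
\end{prop}
\begin{proof}
By completeness, the statement is equivalent to the exactness of the $L^2$ Dolbeault complexes. The holomorphic volume forms have norm comparable to $\rho^2$. So the two complexes in \eqref{eq-weights} are dual up to equivalence of norms, and it suffices to treat $\Omega^1$.

\emph{Reduction to sheaves.} Fill in the ends at the $C^\nu$ by the weighted blow-up $\hat V$ of $V$. Compactify $Z$ to $\bar Z$ by taking the closure of $Z_0$ in $\bP(3,3,2,2,1)$. In both cases we add the rational orbifold surface
\[
D=\{xy=zw(z+w)\}\subset\bP(3,3,2,2).
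\]
In an orbifold chart $(s,v_1,v_2)$ with $D=\{s=0\}$, the metric is comparable to $|ds/s|^2+|dv|^2$. The weight $\rho^{-1/4}$ is comparable to $|s|^{-b}$, with $b=1/2$ on $\hat V$ and $b=-1/2$ on $\bar Z$.

For $b\notin\bZ$, the weighted $L^2$ Dolbeault complex of such a chart is a fine resolution of $s^{\lceil b\rceil}\cO$ (compare \cite{CMR}). Indeed, in the variable $s$ the operator $\db$ is invertible on the whole cylinder by the Fourier transform, so it is onto on a punctured disc. The K\"unneth formula for Hilbert complexes with closed range gives the general case. Hence near $D$ our complex resolves $\Omega^1(\log D)(-D)$ on $\hat V$, and $\Omega^1(\log D)$ on $\bar Z$.

\emph{The piece $M$.} For a coherent sheaf that equals $\Omega^1$ over the cusps, write $H^q_{(2)}$ for its cohomology with the $L^2$ condition there. This is hypercohomology on the space obtained by adding one point for each cusp. In particular long exact sequences, the Mayer--Vietoris sequence and the Leray spectral sequence apply.

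By Lemmas \ref{lem-gap} and \ref{lem-X}(i), $H^\bullet_{(2)}(X_\infty,\Omega^1(\log E))=0$. The $E_{a,e}$ are rational. So the residue sequence shows that $H^q_{(2)}(X_\infty,\Omega^1)$ vanishes for $q\ne1$, and has the classes of the $E_{a,e}$ as a basis for $q=1$. Define $\mathcal K$ by
\[
0\to\mathcal K\to\Omega^1_{X_\infty}\to\textstyle\bigoplus_{\nu,i}\Omega^1_{C^\nu_i}\to0 .
\]
On $H^1$, the last map is given by the intersection matrix of Proposition \ref{prop-pairs}. Hence $H^\bullet_{(2)}(X_\infty,\mathcal K)=0$.

It remains to compare the two modifications $U$ and $\hat V$ of $V$. Let $p:V'\to V$ be a proper modification at the origin, with reduced fibre $\Sigma$. The Du Bois complexes \cite{DB} satisfy
\[
\underline\Omega^1_V\cong Rp_*\,\mathrm{Cone}(\underline\Omega^1_{V'}\to\underline\Omega^1_\Sigma)[-1].
\]
For an orbifold, $\underline\Omega^1$ is the sheaf of orbifold forms. For a nodal curve it is the sheaf of forms on the normalization. So $\mathcal K|_U$ and $\Omega^1_{\hat V}(\log D)(-D)$ have isomorphic derived direct images on $V$, by an isomorphism that is the identity on $V\setminus0$. By the Mayer--Vietoris sequence, the $L^2$ complex of $M$ is exact.

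\emph{The piece $Z$.} We must show that $H^\bullet(\bar Z,\Omega^1(\log D))=0$. We use complex coefficients. The Milnor fibre of $V$ is a bouquet of four $3$-spheres. Its intersection form is the skew form of the $D_4$ diagram, whose radical has dimension two and is the image of $H_3$ of the link.

The node of $Z_0$ belongs to a morsification of $V$. The diagram is connected, so the vanishing cycle $\delta$ of this node is not in the radical. Therefore
\[
H_1(Z)=H_2(Z)=H_4(Z)=0,\qquad H_3(Z)=\delta^\perp/\delta,
\]
and $H_3(Z)$ comes from the link. Since $H^3(D)=0$, the residue map $H^3(Z)\to H^2(D)(-1)$ is injective. Its target has type $(2,2)$.

Let $\bar Z'$ be the blow-up of $\bar Z$ along the exceptional $\bP^1$, and put $Z'=\bar Z'\setminus D$. Then $\bar Z'$ is a projective orbifold. By \cite{Ste},
\[
H^q(\bar Z',\Omega^1(\log D))=\mathrm{Gr}^1_FH^{q+1}(Z').
\]
The blow-up adds one class of type $(1,1)$ and one of type $(2,2)$. So this group has dimension one for $q=1$, and it vanishes otherwise. By the blow-up formula it also equals
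\[
H^q(\bar Z,\Omega^1(\log D))\oplus H^{q-1}(\bP^1,\cO).
\]
The required vanishing follows.
\end{proof}

\section{Proof of Theorem \ref{thm-precise}}

Choose $k$ and $d$ as in Proposition \ref{prop-eps}. Write $\ep_\nu=\ep_\nu(u_n)$ and $\ep=n^{-d}$. All constants below are independent of $n$. The analysis follows the usual pattern for gluing along long necks (see \cite{Don}).

\medskip\noindent\textbf{Step 1: an almost complex manifold.}
Fix a small $r_0>0$ and a cutoff function $\chi$, with $\chi(r)=1$ for $r\le r_0$ and $\chi(r)=0$ for $r\ge2r_0$. For each $\nu$, the manifold $X_n$ contains a small resolution of
\[
\{xy=zw(z+w-\ep_\nu),\ r<3r_0\}.
\]
Replace it by
\[
\{xy=zw(z+w-\ep_\nu)+\chi(r)\,\ep_\nu^3/27,\ r<3r_0\},
\]
with a small resolution of the single node. Call the resulting closed manifold $Y_n$.

It is a complex manifold outside the collars $r_0\le r\le2r_0$. On the collars it is $O(\ep^3)$-close to a complex submanifold of $\bC^4$. So it has an almost complex structure whose Nijenhuis tensor $N_0$ is supported in the collars and is $O(\ep^3)$ in every $C^l$ norm. The action of $s=\ep_\nu^{1/2}$ identifies the part $r\le r_0/|\ep_\nu|$ of $Z$ with the part $r\le r_0$ of $Y_n$.

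Give $Y_n$ a Hermitian metric and a weight $\rho$ as follows.
\begin{itemize}
\item On the parts $r\le r_0$, use the metric of $Z$, and $|\ep_\nu|$ times the weight of $Z$.
\item Outside the preimage of a fixed compact subset of $O_\infty$, use the homogeneous metric and $\rho=1$.
\item In between, choose them to converge smoothly to the metric and weight of $M$.
\end{itemize}
The last choice is compatible with the first because $g_{\rm cyl}$ is invariant. The data then converge to those of $M$ on every compact subset of $M$. The curvature, the torsion and $d\log\rho$ are uniformly bounded together with their derivatives, and $\rho\ge c\,\ep$.

\medskip\noindent\textbf{Step 2: linear estimates.}
Given $\eta>0$, choose a partition $\sum\chi_i^2=1$ with $\sum|d\chi_i|^2\le\eta$ such that each $\chi_i$ is supported in one of the following:
\begin{itemize}
\item a copy of a part of $Z$;
\item the locally homogeneous part;
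\item a fixed large compact subset of $M$.
\end{itemize}
This is possible for large $n$, because the overlaps become arbitrarily long. We have
\[
\sum_i\|\mathsf D(\chi_i\phi)\|^2\le\|\mathsf D\phi\|^2+C\eta\|\phi\|^2 .
\]
By Lemma \ref{lem-gap} and Proposition \ref{prop-gap}, for large $n$ the left side is at least $c\|\phi\|^2$, with $c$ independent of $\eta$. So $\mathsf D$ is uniformly bounded below on $Y_n$, for values in $\Omega^1$ and in $T$.

The operator $\mathsf D$ is elliptic and self-adjoint even when $\db^2\ne0$. Hence it is invertible. Let $\|\cdot\|_l$ denote the Sobolev norm with $l$ derivatives and the weights \eqref{eq-weights}. Then
\begin{equation}\label{eq-inverse}
\|\phi\|_{l+1}\le C_l\|\mathsf D\phi\|_l .
\end{equation}
The elliptic estimates used here follow by integration by parts, and they need no bound on the injectivity radius.

The injectivity radius is bounded below except over the two tubes. There a ball of fixed small radius in $G$ covers its image at most $Cn^2$ times, because the core geodesics have length at least $cn^{-2}$. Since $n\le\ep^{-1}$ and $\rho\ge c\,\ep$, the Sobolev inequality gives, for $T$-valued forms,
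\begin{equation}\label{eq-sobolev}
|\phi|_{C^6}\le C(n+\ep^{-9/4})\|\phi\|_{10}\le C\ep^{-9/4}\|\phi\|_{10}.
\end{equation}

\medskip\noindent\textbf{Step 3: integrability.}
The graph of a small $\phi\in A^{0,1}(T)$ defines an almost complex structure. Its Nijenhuis tensor is
\[
N(\phi)=N_0+\db\phi+Q(\phi)\in A^{0,2}(T).
\]
Here $Q$ is a polynomial in $\phi$ and $\nabla\phi$ with uniformly bounded coefficients. Its terms have degree at least two and are at most linear in $\nabla\phi$. We solve
\begin{equation}\label{eq-MC}
\mathsf D(\phi+\psi)=-N_0-Q(\phi),\qquad \phi\in A^{0,1}(T),\quad \psi\in A^{0,3}(T).
\end{equation}
We have $\|N_0\|_9\le C\ep^3$. On a ball of radius $C'\ep^3$, the Leibniz rule and \eqref{eq-sobolev} give
\[
\|Q(\phi)-Q(\phi')\|_9\le C\ep^{3/4}\|\phi-\phi'\|_{10}.
\]
By \eqref{eq-inverse} and the contraction principle, \eqref{eq-MC} has a solution for large $n$, with $|\phi|_{C^6}=O(\ep^{3/4})$. It is smooth by elliptic regularity.

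The $(0,2)$-part of \eqref{eq-MC} reads $N(\phi)=-\db^*\psi=-\mathsf D\psi$. The Nijenhuis tensor of any almost complex structure is closed under that structure's own $\db$ operator, because $d^2=0$. Hence
\[
\db N(\phi)=A_1\nabla N(\phi)+A_0N(\phi),\qquad |A_1|_{C^1}+|A_0|_{C^0}\le C|\phi|_{C^1}.
\]
Pair this with $\psi$, integrate by parts, and use \eqref{eq-inverse}:
\[
\|\mathsf D\psi\|^2=|\langle\db N(\phi),\psi\rangle|
\le C\ep^{3/4}\|\mathsf D\psi\|\,\|\psi\|_1
\le C\ep^{3/4}\|\mathsf D\psi\|^2 .
\]
So $N(\phi)=0$ for large $n$. By the Newlander--Nirenberg theorem we obtain a compact complex threefold $Y$.

Under the natural bundle identifications, the operator $\mathsf D$ of $Y$ on $\Omega^1$-valued forms differs from that of $Y_n$ by a first order operator with coefficients $O(\ep^{3/4})$. By \eqref{eq-inverse} it has no kernel. This proves \eqref{eq-van}.

\medskip\noindent\textbf{Step 4: topology.}
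As a smooth manifold, $Y$ is obtained from $X_n$ by removing neighbourhoods of the $C^\nu$ and inserting copies of $Z$. The $C^\nu$ have real codimension four, so their complement is simply connected. The space $Z$ is simply connected because the Milnor fibre is. Hence $\pi_1(Y)=1$.

The canonical bundle is topologically trivial on each piece. The pieces meet along copies of the link of $V$, which is simply connected. So $c_1(Y)=0$ by the Mayer--Vietoris sequence.

Finally consider the classes
\[
\xi_e=\sum_a[E_{a,e}]\in H^2(X_n;\bZ/2).
\]
By Lemma \ref{lem-curves}(i) they vanish on every $C^\nu_i$, and hence near each $C^\nu$. Their restrictions to the complement of the $C^\nu$ therefore extend to $Y$. Restriction from $X_n$ to this complement is injective on $H^2$.

Over each vertex of the graph there is a point of type $\bC^3/F$. An exceptional curve over it has intersection numbers $1,-1,-1$ with the three divisors there, and these divisors belong to the three edges at the vertex. So the span of the $\xi_e$ has dimension at least the rank modulo $2$ of the incidence matrix of the graph. The graph is connected with $2m^2$ vertices, so this rank is $2m^2-1$. Thus $\dim H^2(Y;\bZ/2)\ge2m^2-1$, and Theorem \ref{thm-precise} is proved. \qed

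\end{document}
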